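\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\Omega}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Winding Lipschitz Domains]{Failure of the maximum principle for the
Stokes and Lam\'e systems on Lipschitz Domains in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge 36$ we construct a Lipschitz domain, winding along a
logarithmic spiral, on which the Stokes system has an unbounded solution of
finite energy with smooth boundary values. The same is done in high dimensions
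for each Lam\'e system other than the vector Laplacian. On these domains the
$L^p$ Dirichlet problem is not solvable for large $p$.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Let $\D\subset\R^n$ be a bounded Lipschitz domain and let $-1<k\le\infty$,
$k\ne0$. We consider the system
\begin{equation}\label{System}
-\Delta u+\nabla P=0,\qquad \dv u+P/k=0
\end{equation}
for a vector field $u$ and a function $P$ on $\D$. For finite $k$ this is the
Lam\'e system $\mu\Delta u+(\lambda+\mu)\nabla\dv u=0$ with
$k=(\lambda+\mu)/\mu$; elastic materials have $k>0$. For $k=\infty$ it is the
Stokes system. The \emph{weak maximum principle} holds on $\D$ if
$\|u\|_{L^\infty(\D)}\le C\|f\|_{L^\infty(\partial\D)}$ for all solutions
$u\in H^1(\D)$ with smooth boundary values $f$. The \emph{$L^p$ Dirichlet
problem is solvable} if these solutions satisfy
$\|u^*\|_{L^p(\partial\D)}\le C\|f\|_{L^p(\partial\D)}$, where
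\[u^*(\xi)=\sup\{|u(x)|:x\in\D,\ |x-\xi|<2\dist(x,\partial\D)\}.\]

Solvability for $p$ near $2$ was established in 1988, in all dimensions, by
Dahlberg, Kenig and Verchota \cite{DKV} for the Lam\'e system and by Fabes,
Kenig and Verchota \cite{FKV} for the Stokes system. For harmonic functions one
reaches all $p>2$ by interpolating with the maximum principle, but for systems
that principle is itself the difficulty. In 1990 Dahlberg and Kenig \cite{DK}
proved the weak maximum principle, and solvability for all $p\geq2$, for the
Lam\'e system in $\R^3$. Shen \cite{Shen95} did the same for the Stokes system
in 1995. For $n\ge4$ the best range known on a general Lipschitz domain is
\[2-\varepsilon<p<\frac{2(n-1)}{n-3}+\varepsilon,\]
due to Shen \cite{Shen06a} for elliptic systems and to Kilty \cite{Kilty} for
the Stokes system. Whether the three-dimensional theorems hold in all dimensions
has remained open; see \cite{Kenig,Shen06a,Shen06b} for background.

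For equations of higher order there are counterexamples, and they come from
cones. The Agmon--Miranda principle for $\Delta^2$ fails in this way when
$n\ge4$ (see \cite{PV,KMR}). Maz'ya and Nazarov \cite{MN} found unbounded
solutions outside a thin cone for a fourth order operator whose fundamental
solution changes sign. That mechanism is not available for the Stokes system or
for elastic materials, whose fundamental matrices are positive definite. To our
knowledge no counterexample was known for these systems, in any dimension or for
any $p>2$.

We obtain one by a construction with a parallel in several complex variables. The worm
domains of Diederich and Forn\ae{}ss \cite{DF} turn at a constant rate with
respect to the logarithm of a radius. Barrett \cite{Barrett} stretched them in
one direction to a dilation invariant model, on which the winding produces a
pole of a Fourier transform and hence a singular homogeneous function. Barrett
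and \c{S}ahuto\u{g}lu \cite{BS} added variables that take no part in the
winding, and found that any given winding destroys $L^p$ estimates for the
Bergman projection once there are enough such variables. Our domains have
similar features, and the winding and the extra variables are both needed in the
proof. However, stretching does not preserve \eqref{System},
so we cannot carry an estimate over to the model as in \cite{Barrett,BS}. We
carry the pole back from the model instead.

Let $n\ge4$ and $m=n-1$. We write points of $\R^n$ as $x=(y,t)\in\R^m\times\R$
with $y=(z,y')\in\C\times\R^{m-2}$, and we identify $\C$ with the plane
$\{y'=0\}$ of $\R^m$. Put
\[\rho=1/64,\qquad R(z,y',t)=(e^{i\omega}z,y',t),\qquad \sigma=\rho R .\]
The maps $R$ and $\sigma$ act on $\R^m$ as well. Let $E\subset\R^m$ be a closed
solid ellipsoid centered at $0$, with two semiaxes of length $\varepsilon<1$ and
$m-2$ of length $1$, placed so that $e^{i\pi/4}\in\C$ is the direction of a long
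axis and $ie^{i\pi/4}$ that of a short one. With $e_0=(1,0)\in\C\times\R^{m-2}$
and $0<\delta\le1/100$ we set
\[e_j=\sigma^je_0,\qquad K_j=\sigma^j(e_0+\delta E),\qquad
K=\bigcup_{j\in\Z}K_j,\qquad d(y)=\dist(y,\R^m\setminus K).\]
So the $K_j$ are small tilted ellipsoids strung along a logarithmic spiral, and
$\omega$ is the winding from one to the next. Our domains are bounded pieces of
\[\D_L=\{(y,t)\in\R^n:t>\psi_L(y)\},\qquad
\psi_L(y)=\min\{L^2d(y),\,2L|y|\}-L|y| .\]
The parameters will be fixed in this order: first $\varepsilon$, then $\delta$
and $\omega$, and finally $L$.

Let $\kappa=k/(k+2)\in(-1,1]$, so that $\kappa=1$ for the Stokes system.

\begin{theorem}\label{Theorem}
Let $n\ge4$ and suppose that
\begin{equation}\label{Condition}
(n-3)^2\kappa^4>16(1+\kappa)\big(1+(n-3)\kappa\big).
\end{equation}
Then there are a bounded Lipschitz domain $\D\subset\R^n$ with
$0\in\partial\D$, a solution $u\in H^1(\D)$ of \eqref{System}, and constants
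$c,\gamma>0$ with the following properties. The trace of $u$ is the restriction
to $\partial\D$ of a $C^\infty$ field on $\R^n$ that vanishes near $0$, and
\[|u(x_j)|\ge c|x_j|^{-\gamma},\qquad \dist(x_j,\partial\D)\ge c|x_j|\]
along a sequence of points $x_j\in\D$ tending to $0$.
\end{theorem}

For $\kappa=1$, condition \eqref{Condition} reads $(n-3)^2>32(n-2)$. In general
its right side is at most $32(n-2)$, and it tends to $0$ as $\kappa\to-1$. This
gives the first consequence.

\begin{corollary}\label{corollary1}
The weak maximum principle fails on some bounded Lipschitz domain in $\R^n$
\begin{itemize}
\item[i.] for the Stokes system, if $n\ge36$;
\item[ii.] for any Lam\'e system with $k\ne0$, if $n\ge3+33\kappa^{-4}$;
\item[iii.] for the Lam\'e system in any given dimension $n\ge4$, if $k$ is
close enough to $-1$.
\end{itemize}
\end{corollary}

In Theorem \ref{Theorem} we have $u^*\ge|u(x_j)|$ on a boundary ball of radius
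$\dist(x_j,\partial\D)$. Hence $\|u^*\|^p_{L^p}\ge c'|x_j|^{n-1-\gamma p}$ for
all $j$, and we get the second consequence.

\begin{corollary}\label{corollary2}
In each case of Corollary \ref{corollary1} there are a bounded Lipschitz domain
and $p_0<\infty$ such that the $L^p$ Dirichlet problem is not solvable for any
$p>p_0$.
\end{corollary}

\begin{remark}
We do not decide the Stokes case for $4\le n\le35$, and we do not determine the
sharp range of $p$. The systems in iii are strongly elliptic, but they do not
describe elastic materials. For them the fundamental matrix is not positive, so
that part of the result is close in spirit to \cite{MN}.
\end{remark}

Section \ref{Geometry} contains the geometric facts that we need about $\D_L$.
In section \ref{Model} we construct a singular solution on the model domain, and
in section \ref{ProveThm} we transfer it to $\D_L$.

\section{Geometry of the Winding Domains}\label{Geometry}

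In this section $\varepsilon,\delta,\omega$ are fixed. Throughout the paper $L$
runs through the numbers $\rho^{-N}$, $N\in\mathbb N$, with
$L\varepsilon\delta\ge2$. The function $\psi_L$ is Lipschitz and
$\psi_L(\sigma y)=\rho\psi_L(y)$, so $\D_L$ is a Lipschitz graph domain with
$\sigma\D_L=\D_L$. Note that
\begin{equation}\label{Shells}
\{|y-e_j|\le\varepsilon\delta\rho^j\}\subset K_j\subset
\{|y-e_j|\le\rho^j/100\},\qquad |e_j|=\rho^j .
\end{equation}
Let
\[Q=\{|y|<8,\ |t|<8\},\qquad Q'=\{|y|\le4,\ |t|\le4\},\qquad
\Sigma_L=\D_L\cap(Q\setminus Q').\]

\begin{proposition}\label{Geom}
The domains $\D_L$ have the following properties.
\begin{itemize}
\item[i.] If $(y,t)\in Q\setminus\D_L$, then $y\in K$ or $|y|\le8/L$.
\item[ii.] A compact subset of the interior of $K_j\times\R$ is disjoint from
$\D_L$ for all large $L$.
\item[iii.] If $g\in L^2(\Sigma_L)$ has integral zero, then there is a field
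$\beta\in H^1_0(\Sigma_L)$ with $\dv\beta=g$ and
$\|\nabla\beta\|_{L^2}\le C\|g\|_{L^2}$, where $C$ does not depend on $L$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $\psi_L(y)=-L|y|$ outside $K$, and $\psi_L(y)=L|y|$ where
$Ld(y)\ge2|y|$. This proves i and ii.

A bounded domain is a John domain with center $x_*$ and constant $c$ if each of
its points can be joined to $x_*$ by a curve whose distance from the boundary is
at least $c$ times the length already travelled. Acosta, Dur\'an and Muschietti
\cite{ADM} proved the conclusion of iii on such domains, with $C$ depending only
on $n$, $c$, the diameter, and the distance from $x_*$ to the boundary. We will
show that $\Sigma_L$ is a John domain with center $x_*=(6e_0,0)$, uniformly in
$L$. It contains the fixed Lipschitz domain $\{4<|y|<8,\ |t|<8\}$, so only
starting points with $4<|t|<8$ need attention.

Fix such a $t$ and let $Z(t)=\{y:|y|\ge8\text{ or }\psi_L(y)\ge t\}$. On $K_j$
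we have $L|y|<4$ if $j\ge N$, and $L|y|>8$ if $j<N$. It follows that $Z(t)$
consists of the set $\{|y|\ge8\}$, the sets
\[C_j(t)=\{y\in K_j:L^2d(y)-L|y|\ge t\},\qquad 0\le j<N,\]
and, when $t<0$, the ball $\{|y|\le|t|/L\}$. The function $L^2d(y)-L|y|$ is
concave on $K_j$, and its value at $e_j$ is
$L\rho^j(L\varepsilon\delta-1)\ge64$. Therefore $C_j(t)$ is a convex set
containing $e_j$. Moreover, if $t<t_1<8$, a point of $C_j(t)$ reaches $C_j(t_1)$
after moving toward $e_j$ by at most $t_1-t$. So $h(y,t)=\dist(y,Z(t))$ is
$1$-Lipschitz in each of $y$ and $t$ on the two slabs $4<\pm t<8$, and there
\begin{equation}\label{Distance}
\dist\big((y,t),\partial\Sigma_L\big)\ge\min\{h(y,t)/2,\ |t|-4,\ 8-|t|\}.
\end{equation}

We first join a point $y\notin Z(t)$ to $6e_0$, keeping $t$ fixed. Let $Y$ be
the set defined by the conditions
\[|y|\le6,\qquad |y-e_j|\ge\rho^j/4\ \text{ for }0\le j<N,\qquad
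|y|\ge2|t|/L\ \text{ if }t<0.\]
By \eqref{Shells} we have $h\ge|y|/10$ on $Y$. If $y\notin Y$, exactly one of
these conditions fails, and the corresponding piece of $Z(t)$ is the nearest
one. Move straight away from the nearest point of that piece until $Y$ is
reached. On this segment $h$ grows at unit rate, and the length of the segment
is at most the modulus of its endpoint.

From a point $(z,y')\in Y$ with $z\neq0$, move along a great circle of the
sphere of radius $|y|$ until $z=0$, keeping the directions of $z$ and $y'$ fixed
(any direction will do if $y'=0$). Each distance $|y-e_j|$ either increases or
stays at least $\rho^j$, so we remain in $Y$. Next move radially in
$\{z=0\}$ to the sphere $|y|=6$, and then along a quarter of a great circle to
$6e_0$. These two pieces lie in $Y$ too. While we are in $Y$, the length $s$
travelled from the start is at most $6|y|$. Hence $s\le36$ and $h\ge s/60$ along
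the entire curve.

Now follow this curve while letting $|t|$ drift toward $6$ at speed $1/120$,
stopping the drift if $|t|=6$. By \eqref{Distance} the distance to
$\partial\Sigma_L$ is at least $s/240$, and the new length is at most $2s$.
Finish by going from $(6e_0,t)$ straight to $x_*$. On this last segment the
distance to $\partial\Sigma_L$ equals $\min\{2,8-|t|\}$. This gives a John
constant independent of $L$.
\end{proof}

\section{Model Domains}\label{Model}

Parts i and ii of Proposition \ref{Geom} say that as $L\to\infty$ the domains
$\D_L$ approach, within $Q$, the model domain
\[D=\big(\R^m\setminus(K\cup\{0\})\big)\times\R .\]
We look for a solution on $D$ that does not depend on $t$, so in this section we
work in $\R^m$, where $m\ge3$.

Call a field \emph{admissible} if $k<\infty$, or if $k=\infty$ and the field is
divergence free. In any dimension let
\[\B(u,v)=\int\nabla u:\nabla\overline v+k\dv u\,\dv\overline v,\]
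with the second term omitted when $k=\infty$. Let $\dot H^1$ be the completion
of the test fields in the norm $\|\nabla u\|_{L^2}$. On this space
$\|\dv u\|_{L^2}\le\|\nabla u\|_{L^2}$, and therefore
\begin{equation}\label{Coercive}
\B(u,u)\ge\min\{1,1+k\}\,\|\nabla u\|^2_{L^2}.
\end{equation}
The fundamental matrix of \eqref{System} in $\R^m$ is
\[\Gamma(y)=c_{m,k}\,|y|^{2-m}
\Big(I+(m-2)\kappa\,\frac{y\otimes y}{|y|^2}\Big),\qquad c_{m,k}>0 .\]

Let $X$ be the space of real admissible fields in $H^1(E)$ that commute with the
reflection $(z,y')\mapsto(z,-y')$. For $g\in X$ let $W_g$ minimize $\B(W,W)$
among the admissible $W\in\dot H^1$ that equal $g$ on $E$. Then $W_g$ is linear
in $g$ and commutes with the reflection. There is $P_g\in L^2(\R^m)$ such that
\begin{equation}\label{Weak}
\int\nabla W_g:\nabla\varphi-P_g\dv\varphi=0\quad
\text{ for all }\varphi\in\dot H^1\text{ vanishing on }E,
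\end{equation}
and $\|\nabla W_g\|_{L^2}+\|P_g\|_{L^2}\le C\|g\|_X$. For finite $k$ one takes
$P_g=-k\dv W_g$. For $k=\infty$ this is the standard theory of the exterior
Stokes problem \cite[Chapter V]{Galdi}, with $P_g=0$ on $E$. The distribution
$-\Delta W_g+\nabla P_g$ is supported in $E$ and has $H^{-1}$ norm
$O(\|g\|_X)$, and $W_g$ is its convolution with $\Gamma$. Let $F(g)$ be its
integral. By symmetry $F(g)\in\C$. For $|y|\ge2$, Taylor's formula gives
\begin{equation}\label{FarField}
|W_g(y)-\Gamma(y)F(g)|+|\nabla W_g(y)|+|P_g(y)|\le C|y|^{1-m}\|g\|_X .
\end{equation}

The restriction of $F$ to the constant fields $V\in\C$ is a real linear map
$M:\C\to\C$, the drag matrix of $E$. The matrix $\Gamma(e_0)$ also preserves
$\C$. The extra variables enter through the next proposition.

\begin{proposition}\label{Drag}
Assume \eqref{Condition}. If $\varepsilon$ is small enough, then there is
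$V\in\C$ for which the Euclidean inner product $V\cdot\Gamma(e_0)MV$ is negative.
\end{proposition}

Its proof is given at the end of the section. We fix such $\varepsilon$ and $V$
and construct the singular solution.

\begin{proposition}\label{Singular}
Assume \eqref{Condition}. There are $\delta\in(0,1/100]$, $\omega\in\R$,
$a\in(1,2)$, a nonzero admissible field $u\in H^1_{loc}(\R^m)$, and
$P\in L^2_{loc}(\R^m)$, with $P=-k\dv u$ if $k<\infty$, such that
\[u=0\ \text{ on }K,\qquad u(\sigma y)=aRu(y),\]
and
\begin{equation}\label{WeakModel}
\int\nabla u:\nabla\varphi-P\dv\varphi=0
\end{equation}
for all compactly supported $\varphi\in H^1(\R^m)$ that vanish on $K$.
\end{proposition}

\begin{proof}
Let $\tau_0=-(\Gamma(e_0)MV)/V$, a quotient of complex numbers. Proposition
\ref{Drag} says that $\re\tau_0>0$. Fix a closed disc $\Theta$ centered at
$\tau_0$ in the open right half plane. For $\tau\in\Theta$ and small $\delta$
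define $a$ and $\omega$ by
\[\zeta=ae^{i\omega}=1+\eta\tau,\qquad \eta=\delta^{m-2}.\]
Then $1<a<2$. For $g\in X$ put
\[w(y)=W_g\Big(\frac{y-e_0}{\delta}\Big),\qquad
w_j(y)=a^jR^jw(\sigma^{-j}y),\qquad u=\sum_{j\in\Z}w_j .\]
The constants below do not depend on $\tau$, $\delta$ or $g$. By
\eqref{FarField},
\begin{gather}
|w(y)|+|y-e_0|\,|\nabla w(y)|\le C\eta|y-e_0|^{2-m}\|g\|_X
\quad\text{ if }|y-e_0|\ge1/2,\label{Small}\\
w(0)=\eta\big(\Gamma(e_0)F(g)+O(\delta\|g\|_X)\big),\label{Origin}
\end{gather}
and $w(0)\in\C$ by symmetry.

We have $\|\nabla w_j\|_{L^2}=(a\rho^{(m-2)/2})^j\|\nabla w\|_{L^2}$ and
$a\rho^{(m-2)/2}\le1/4$. So the sum over $j\ge0$ converges in $\dot H^1$, and
the sum of the correspondingly rescaled copies of $P_g$ converges in $L^2$. As
$j\to-\infty$, \eqref{FarField} shows that on each compact set $w_j=O(a^j)$,
while its gradient and its pressure are $O(\rho^{|j|})$. Thus $u$ and the total
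pressure $P$ are well defined, $u(\sigma y)=aRu(y)$, and \eqref{WeakModel}
follows from \eqref{Weak} term by term. It remains to choose $\tau$ and $g$ so
that $u$ vanishes on $K_0$, and hence on $K$, but not identically.

Consider the annulus $A=\{1/2\le|y|\le2\}$. By \eqref{Small} we have, in the
norm of $C^1(A)$,
\begin{align*}
w_j&=O\big(\eta\,a^j\rho^{j(m-2)}\|g\|_X\big)&&\text{for }j\ge1,\\
w_j&=\zeta^jw(0)+O\big(\eta\,\rho^{|j|}\|g\|_X\big)&&\text{for }j\le-1 .
\end{align*}
The main terms add up to a simple pole at $\zeta=1$. Using \eqref{Origin} and
$\eta\le\delta$ we get
\begin{equation}\label{Pole}
\sum_{j\ne0}w_j=\frac{w(0)}{\zeta-1}+O(\eta\|g\|_X)
=\frac{\Gamma(e_0)F(g)}{\tau}+O(\delta\|g\|_X)\quad\text{ in }C^1(A).
\end{equation}
Consequently, as a function of $y\in E$,
\begin{equation}\label{OnObstacle}
u(e_0+\delta y)=g+\mathcal R_\tau g+\tau^{-1}\Gamma(e_0)F(g),
\end{equation}
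where $\mathcal R_\tau:X\to X$ is linear and has norm $O(\delta)$. It depends
continuously on $\tau$, since for fixed $\delta$ the series converge uniformly
for $\tau\in\Theta$.

For small $\delta$ put $g_\tau=(I+\mathcal R_\tau)^{-1}V=V+O(\delta)$. The
continuous map
\[\tau\mapsto-\big(\Gamma(e_0)F(g_\tau)\big)/V=\tau_0+O(\delta)\]
sends $\Theta$ into itself, so it has a fixed point $\tau$ by Brouwer's theorem.
For this $\tau$ and $g=g_\tau$, the right side of \eqref{OnObstacle} is
$V-V=0$. Finally, \eqref{Small} and \eqref{Pole} give $u=-V+O(\delta)$ near
$-e_0$, so $u\ne0$.
\end{proof}

\begin{remark}
To leading order we have solved $\tau V=-\Gamma(e_0)MV$, where $\re\tau$
measures the growth and $\operatorname{Im}\tau$ the winding. If $\kappa>0$, then
$\Gamma(e_0)$ and $M$ are positive definite, so their product has positive
eigenvalues. Without winding $\tau$ would be real, and hence negative, and there
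would be no growth.
\end{remark}

For Proposition \ref{Drag} we need the drag of a thin ellipsoid. For the Stokes
system in $\R^3$ this calculation goes back to Oberbeck \cite{Oberbeck}.

\begin{lemma}\label{Ellipsoid}
For small $\varepsilon$, the map $M^{-1}$ is a positive multiple of a symmetric
matrix $H_\varepsilon$ with eigenvectors $e^{i\pi/4}$ and $ie^{i\pi/4}$, whose
eigenvalues tend to $1+\kappa$ and $1$, respectively, as $\varepsilon\to0$.
\end{lemma}

\begin{proof}
Use coordinates along the axes of $E$, and let $b_1,\dots,b_m$ be the semiaxes.
By Dirichlet's classical formula for the potential of an ellipsoid (see
\cite{KL}),
\[\Phi(y):=\int_E|y-\xi|^{2-m}d\xi=\Phi_0-\sum_iA_iy_i^2\quad\text{ for }y\in E,\]
with all $A_i>0$. Taking the Laplacian shows that $\sum A_i$ depends only on
$m$.

Let $\mathbf n$ be the outer unit normal of $E$, and let
$d\mathfrak m=(\xi\cdot\mathbf n)\,dS$ on $\partial E$. The potential of $sE$ is
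$s^2\Phi(y/s)$. Differentiating at $s=1$ we find, for $y$ inside $E$,
\[\int|y-\xi|^{2-m}d\mathfrak m(\xi)=2\Phi_0 .\]
Since $\xi_i\,d\mathfrak m=b_i^2\mathbf n_i\,dS$, the divergence theorem now
gives
\[\int(y_i-\xi_i)|y-\xi|^{2-m}d\mathfrak m(\xi)
=2\Phi_0y_i+b_i^2\partial_i\Phi=2\Phi_0(1-s_i)y_i,\qquad s_i=b_i^2A_i/\Phi_0 .\]
Differentiation with respect to $y_l$ yields
\[(m-2)\int\frac{(y_i-\xi_i)(y_l-\xi_l)}{|y-\xi|^{m}}\,d\mathfrak m(\xi)
=2\Phi_0s_i\delta_{il},\]
and the trace of this identity is $\sum s_i=m-2$. Therefore
\[\Gamma*\mathfrak m=2c_{m,k}\Phi_0\operatorname{diag}(1+\kappa s_i)
\quad\text{ on }E .\]
For $v\in\C$ the field $W=(\Gamma*\mathfrak m)v$ is admissible, belongs to
$\dot H^1$, and satisfies $\B(W,\varphi)=0$ for all admissible $\varphi$
vanishing on $E$. So it is the minimizer for its constant value on $E$, and the
corresponding value of $F$ is $\mathfrak m(\partial E)v$. We may thus take for
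$H_\varepsilon$ the restriction of $\operatorname{diag}(1+\kappa s_i)$ to $\C$.

The ellipsoid $E$ contains the product of a disc of radius $\varepsilon/2$ and
an $(m-2)$-dimensional ball of radius $1/2$. Hence
$\Phi_0\ge c\,\varepsilon^2\ln(1/\varepsilon)$, and $s_i\to0$ for the two short
axes. The other $m-2$ numbers $s_i$ are equal by symmetry, so they tend to $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Drag}]
Let $q=1+(m-2)\kappa$. In the basis $1,i$ of $\C$, the matrix $\Gamma(e_0)$ is a
positive multiple of $G$ and $H_\varepsilon$ tends to $H$, where
\[G=\begin{pmatrix}q&0\\0&1\end{pmatrix},\qquad
H=\frac12\begin{pmatrix}2+\kappa&\kappa\\ \kappa&2+\kappa\end{pmatrix}.\]
We compute
\[4\det(GH+HG)=4q(2+\kappa)^2-(q+1)^2\kappa^2=16q(1+\kappa)-(q-1)^2\kappa^2 .\]
As $m-2=n-3$, this is negative exactly when \eqref{Condition} holds. In that
case there is $v\in\C$ with $Hv\cdot Gv<0$, and then $H_\varepsilon v\cdot Gv<0$
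for small $\varepsilon$. Take $V=H_\varepsilon v$.
\end{proof}

\section{Proof of Theorem \ref{Theorem}}\label{ProveThm}

We keep $\delta,\omega,a,u,P$ from Proposition \ref{Singular} and return to
$\R^n$. Theorem \ref{Theorem} is the combination of Lemmas \ref{Eigenvalue} and
\ref{BadSolution}. Fields are now complex valued, and norms and the form $\B$
are taken over $Q$ unless another set is indicated.

Let $\mathcal V_L$ be the space of admissible fields in $H^1_0(Q)$ that vanish
almost everywhere outside $\D_L$. Let $\mathcal S_L$ be the space of admissible
$v\in H^1(Q)$ that vanish almost everywhere outside $\D_L$ and satisfy
$\B(v,\varphi)=0$ for all $\varphi\in\mathcal V_L$. This is a closed subspace of
$H^1(Q)$. Its elements solve \eqref{System} in $Q\cap\D_L$; for $k=\infty$ the
pressure is supplied by de Rham's theorem. The operator
\[Tv(x)=R^{-1}v(\sigma x)\]
is bounded on $H^1(Q)$. It maps $\mathcal S_L$ into itself, because
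$\sigma\D_L=\D_L$ and \eqref{System} is invariant under rotations and dilations.
The field $U(y,t)=(u(y),0)$ is a nonzero element of $H^1(Q)$ with $TU=aU$.

\begin{lemma}\label{Caccioppoli}
There is a constant $C_0$, independent of $L$, such that
\[\|Tv\|_{H^1}^2\le C_0\|v\|_{H^1}\|v\|_{L^2}\quad\text{ for }v\in\mathcal S_L .\]
\end{lemma}

\begin{proof}
Fix a real function $\chi\in C_0^\infty(Q)$ equal to $1$ on $Q'$. The terms with
two derivatives of $v$ cancel in the difference $\B(\chi v,\chi v)-\B(v,\chi^2v)$,
so this difference is $O(\|v\|_{H^1}\|v\|_{L^2})$. If $k<\infty$, then
$\chi^2v\in\mathcal V_L$ and $\B(v,\chi^2v)=0$.

If $k=\infty$, then $\dv(\chi^2v)=v\cdot\nabla\chi^2$ vanishes outside
$\Sigma_L$ and has integral zero. Proposition \ref{Geom} provides
$\beta\in H^1_0(\Sigma_L)$ with the same divergence and
$\|\nabla\beta\|_{L^2}\le C\|v\|_{L^2}$. Then $\chi^2v-\beta\in\mathcal V_L$, so
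\[|\B(v,\chi^2v)|=|\B(v,\beta)|\le C\|v\|_{H^1}\|v\|_{L^2}.\]
In both cases \eqref{Coercive} gives
$\|\chi v\|^2_{H^1}\le C\|v\|_{H^1}\|v\|_{L^2}$. Since $\sigma Q\subset Q'$, the
lemma follows.
\end{proof}

\begin{lemma}\label{Approximation}
There are $v_L\in\mathcal S_L$ such that $v_L\to U$ in $H^1(Q)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Fix a smooth function $\theta$ on $\R^m$ that equals $0$ for $|y|\le8$ and $1$
for $|y|\ge16$. If $k<\infty$, let $\tilde u=\theta u$. If $k=\infty$, then
$u\cdot\nabla\theta=\dv((\theta-1)u)$ has integral zero, and we let
$\tilde u=\theta u-\beta$ with $\beta\in H^1_0(\{8<|y|<16\})$ and
$\dv\beta=u\cdot\nabla\theta$. This annulus does not meet $K$. So in both cases
$\tilde u$ is admissible, vanishes on $K$ and for $|y|\le8$, and equals $u$ for
$|y|\ge16$. For $L=\rho^{-N}$ put
\[U_L(y,t)=\big(a^NR^N\tilde u(\sigma^{-N}y),\,0\big).\]
By Proposition \ref{Geom}.i, $U_L$ vanishes on $Q\setminus\D_L$. The same
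formula with $u$ in place of $\tilde u$ gives $U$. Hence
$\|U_L-U\|_{H^1}\le C(a\rho^{(m-2)/2})^N\to0$.

By \eqref{Coercive} there is $\varphi_L\in\mathcal V_L$ such that
$v_L=U_L-\varphi_L$ belongs to $\mathcal S_L$. The fields $\varphi_L$ are
bounded in $H^1_0(Q)$, and
\[\B(\varphi_L,\varphi_L)=\B(U_L,\varphi_L)=\B(U,\varphi_L)+o(1).\]
It is therefore enough to show that $\B(U,\varphi)=0$ whenever $\varphi$ is the
weak limit of a subsequence of the $\varphi_L$. Such a field is real and
admissible, and by Proposition \ref{Geom}.ii it vanishes on $K\times\R$. Extend
it by zero and write $\varphi=(\varphi',\varphi_n)$. Then
\[\B(U,\varphi)=\iint\big(\nabla_yu:\nabla_y\varphi'-P\dv_y\varphi'\big)\,dy\,dt
-\iint P\,\partial_t\varphi_n\,dt\,dy .\]
The first integral is zero by \eqref{WeakModel}, applied for almost every $t$.
The second is zero because $P$ does not depend on $t$.
\end{proof}

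The next lemma carries the pole back from $D$ to $\D_L$. That a uniform
inequality between two norms makes isolated eigenvalues stable is a known
principle; compare Keller and Liverani \cite{KeLi}.

\begin{lemma}\label{Eigenvalue}
For some $L$ there are $\nu\in\C$ and $v\in\mathcal S_L\setminus\{0\}$ such that
$|\nu|>1$ and $Tv=\nu v$.
\end{lemma}

\begin{proof}
Since $H^1(Q)$ embeds compactly in $L^2(Q)$, it has a closed subspace
$\mathcal H$ of finite codimension $r$ on which
$C_0\|v\|_{L^2}\le\|v\|_{H^1}/4$. Let $\Pi_L$ be the orthogonal projection of
$\mathcal S_L$ onto $\mathcal S_L\cap\mathcal H$. Then $\|T\Pi_L\|\le1/2$ by
Lemma \ref{Caccioppoli}. For $|\nu|>1$ we can thus write, on $\mathcal S_L$,
\[\nu-T=(\nu-T\Pi_L)\big(I-J_L(\nu)\big),\qquad
J_L(\nu)=(\nu-T\Pi_L)^{-1}T(I-\Pi_L).\]
The operator $J_L(\nu)$ has rank at most $r$ and norm at most $2\|T\|$. So the
functions $f_L(\nu)=\det(I-J_L(\nu))$ are holomorphic and uniformly bounded on
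$\{|\nu|>1\}\cup\{\infty\}$, with $f_L(\infty)=1$, and their zeros are
eigenvalues of $T$ on $\mathcal S_L$.

Let $v_L$ be as in Lemma \ref{Approximation}. Then $(a-T)v_L\to(a-T)U=0$, and
hence $(I-J_L(a))v_L\to0$. The determinant $f_L(a)$ can be computed on the span
of $v_L$ and the range of $J_L(a)$, which has dimension at most $r+1$. Its
modulus is the product of the singular values there, so
\[|f_L(a)|\le(1+2\|T\|)^r\,
\frac{\|(I-J_L(a))v_L\|_{H^1}}{\|v_L\|_{H^1}}\longrightarrow0 .\]
By Montel's theorem a subsequence of the $f_L$ converges to a holomorphic
function that equals $1$ at $\infty$ and $0$ at $a$. By Hurwitz's theorem some
$f_L$ has a zero.
\end{proof}

\begin{lemma}\label{BadSolution}
With $L$ as in Lemma \ref{Eigenvalue}, the conclusion of Theorem \ref{Theorem}
holds on
\[\D=\{(y,t):|y|<6,\ \psi_L(y)<t<7L\}.\]
\end{lemma}

\begin{proof}
We have $\psi_L\le6L$ for $|y|\le6$, and $\psi_L(y)=-L|y|$ near $|y|=6$. So $\D$
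is a bounded Lipschitz domain. Let $\nu$ and $v$ be as in Lemma
\ref{Eigenvalue}. The relation
\begin{equation}\label{Homogeneous}
v(\sigma x)=\nu Rv(x)
\end{equation}
extends $v$ to a field in $H^1_{loc}(\R^n)$ that vanishes outside $\D_L$ and
solves \eqref{System} in $\D_L$. In particular $v\in H^1(\D)$.

Let $S$ be the compact part of $\partial\D$ where $|y|=6$ or $t=7L$. Each point
of $S$ lies either in $\D_L$ or on a smooth part of $\partial\D_L$, where $v$
has zero boundary values. By interior and boundary regularity, $v|_{\D_L}$ has a
$C^\infty$ extension to a neighborhood of $S$. Multiply this extension by a
cutoff function that equals $1$ on $S$ and is supported close to $S$. The result
is a smooth field on $\R^n$ that vanishes near $0$. It agrees with $v$ on $S$,
and on the rest of $\partial\D$ both vanish.

Choose $x_0\in\D_L$ with $v(x_0)\ne0$ and put $x_j=\sigma^jx_0$. For large $j$
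we have $x_j\in\D$ and
\[|x_j|=\rho^j|x_0|,\qquad
\dist(x_j,\partial\D)=\rho^j\dist(x_0,\partial\D_L).\]
By \eqref{Homogeneous},
\[|v(x_j)|=|\nu|^j|v(x_0)|=c\,|x_j|^{-\gamma},\qquad
\gamma=\frac{\ln|\nu|}{\ln64}>0 .\]
The real and imaginary parts of $v$ solve \eqref{System}, and one of them has
modulus at least $|v(x_j)|/2$ at $x_j$ for infinitely many $j$. That one is the
required solution.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADM} G. Acosta, R. G. Dur\'an, and M. A. Muschietti, \emph{Solutions of
the divergence operator on John domains}, Adv. Math. \textbf{206} (2006),
373--401.

\bibitem{Barrett} D. E. Barrett, \emph{Behavior of the Bergman projection on the
Diederich--Forn\ae{}ss worm}, Acta Math. \textbf{168} (1992), 1--10.

\bibitem{BS} D. E. Barrett and S. \c{S}ahuto\u{g}lu, \emph{Irregularity of the
Bergman projection on worm domains in $\C^n$}, Michigan Math. J. \textbf{61}
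(2012), 187--198.

\bibitem{DK} B. E. J. Dahlberg and C. E. Kenig, \emph{$L^p$ estimates for the
three-dimensional systems of elastostatics on Lipschitz domains}, Analysis and
Partial Differential Equations, Lecture Notes in Pure and Appl. Math., vol. 122,
Dekker, 1990, 621--634.

\bibitem{DKV} B. E. J. Dahlberg, C. E. Kenig, and G. C. Verchota, \emph{Boundary
value problems for the systems of elastostatics in Lipschitz domains}, Duke
Math. J. \textbf{57} (1988), 795--818.

\bibitem{DF} K. Diederich and J. E. Forn\ae{}ss, \emph{Pseudoconvex domains: an
example with nontrivial Nebenh\"ulle}, Math. Ann. \textbf{225} (1977), 275--292.

\bibitem{FKV} E. B. Fabes, C. E. Kenig, and G. C. Verchota, \emph{The Dirichlet
problem for the Stokes system on Lipschitz domains}, Duke Math. J. \textbf{57}
(1988), 769--793.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of
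the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{KeLi} G. Keller and C. Liverani, \emph{Stability of the spectrum for
transfer operators}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{28}
(1999), 141--152.

\bibitem{Kenig} C. E. Kenig, \emph{Harmonic Analysis Techniques for Second Order
Elliptic Boundary Value Problems}, CBMS Regional Conf. Ser. in Math., vol. 83,
Amer. Math. Soc., 1994.

\bibitem{KL} D. Khavinson and E. Lundberg, \emph{A tale of ellipsoids in
potential theory}, Notices Amer. Math. Soc. \textbf{61} (2014), 148--156.

\bibitem{Kilty} J. Kilty, \emph{The $L^p$ Dirichlet problem for the Stokes
system on Lipschitz domains}, Indiana Univ. Math. J. \textbf{58} (2009),
1219--1233.

\bibitem{KMR} V. A. Kozlov, V. G. Maz'ya, and J. Rossmann, \emph{Spectral
Problems Associated with Corner Singularities of Solutions to Elliptic
Equations}, Math. Surveys Monogr., vol. 85, Amer. Math. Soc., 2001.

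\bibitem{MN} V. G. Maz'ya and S. A. Nazarov, \emph{The vertex of a cone can be
nonregular in the Wiener sense for a fourth-order elliptic equation}, Math.
Notes \textbf{39} (1986), 14--16.

\bibitem{Oberbeck} A. Oberbeck, \emph{Ueber station\"are
Fl\"ussigkeitsbewegungen mit Ber\"ucksichtigung der inneren Reibung}, J. Reine
Angew. Math. \textbf{81} (1876), 62--80.

\bibitem{PV} J. Pipher and G. C. Verchota, \emph{The Dirichlet problem in $L^p$
for the biharmonic equation on Lipschitz domains}, Amer. J. Math. \textbf{114}
(1992), 923--972.

\bibitem{Shen95} Z. Shen, \emph{A note on the Dirichlet problem for the Stokes
system in Lipschitz domains}, Proc. Amer. Math. Soc. \textbf{123} (1995),
801--811.

\bibitem{Shen06a} Z. Shen, \emph{The $L^p$ Dirichlet problem for elliptic
systems on Lipschitz domains}, Math. Res. Lett. \textbf{13} (2006), 143--159.

\bibitem{Shen06b} Z. Shen, \emph{Necessary and sufficient conditions for the
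solvability of the $L^p$ Dirichlet problem on Lipschitz domains}, Math. Ann.
\textbf{336} (2006), 697--725.

\end{thebibliography}

\end{document}
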